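\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\nm}[1]{\lVert #1\rVert}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newtheorem{fact}{Fact}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[A multiplicative ergodic theorem without independence]{A multiplicative
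ergodic theorem for Teichm\"uller geometry without independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
\subsection{Overview}

We prove an Oseledets theorem for stationary ergodic products of mapping
classes, assuming only a finite first moment. Such a product singles out
finitely many disjoint subsurfaces, each with a positive exponent and a pair of
uniquely ergodic laminations, and these determine the growth of every measured
lamination (Theorem B). We deduce that a Teichm\"uller geodesic tracks the
product sublinearly if and only if the positive exponents are all equal, and we
compute the least possible error when they are not (Theorem C).

Throughout, $S$ is an oriented surface of genus $g$ with $p$ punctures, where
$3g-3+p\ge1$. Its Teichm\"uller space $\TT$ carries the Teichm\"uller metric
$d$, and the mapping class group $\Gamma=\Mod(S)$ acts on $\TT$ by isometries.
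A point of $\TT$ is \emph{$\epsilon$-thick} if its hyperbolic metric has no
closed geodesic shorter than $\epsilon$. We write $\ML$ for the space of
compactly supported measured laminations, $i$ for intersection number, and
$\nm{\alpha}_x$ for the square root of the extremal length of $\alpha\in\ML$ at
$x\in\TT$. \emph{Curves} are simple, closed, essential and nonperipheral.
\emph{Subsurfaces} are connected and open, with geodesic boundary; $S$ itself
is allowed.

The metric $d$ is neither nonpositively curved \cite{masur75} nor Gromov
hyperbolic \cite{masur-wolf}. Duchin \cite{duchin} proposed a substitute, the
condition that ``thin-framed triangles are thin'': if a detour through $x$ adds
little to the length of a segment $[y,z]$, then $x$ should be near the point
$w\in[y,z]$ with $d(y,w)=d(y,x)$. Her Theorem A gives a linear bound for large
triangles with $x,y,z,w$ all thick, and she applied it to random walks. Other
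thin triangle theorems assume thickness along whole sides \cite{kent-lein},
along a long subsegment \cite{rafi14}, or along a definite proportion of a
segment \cite{ddm}.

Our method is to estimate extremal length by intersection numbers with
laminations that are being contracted. Its simplest instance determines
Duchin's bound up to an additive constant, and needs only one thick point.

\begin{thma}
For each $\epsilon>0$ there is $C=C(S,\epsilon)$ with the following property.
If $w$ is an $\epsilon$-thick point of a geodesic segment $[y,z]$, then for
every $x\in\TT$,
$$D\le d(x,w)\le D+C,\qquad
D=\max\{d(x,y)-d(w,y),\ d(x,z)-d(w,z)\}.$$
When $d(y,w)=d(y,x)$, the number $D$ equals $d(y,x)+d(x,z)-d(y,z)$.
\end{thma}

The proof (\S\ref{s:tri}) is a short variation on an argument of Minsky
\cite{minsky-proj}. The substance of the paper lies in Theorems B and C, where
the laminations have to be produced by the dynamics.

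\subsection{Ergodic theory and products with dependent steps}

Let $\Omega=\Gamma^{\Z}$, let $L$ be the left shift, and let $\PP$ be
\emph{any} $L$-invariant ergodic probability measure. Fix $y\in\TT$ and put
$$u_0=1,\qquad u_{n+1}=u_n\omega_n,\qquad y_n=u_ny\qquad(n\in\Z).$$
We always assume a finite first moment: $\int d(y,y_1)\,d\PP<\infty$. Every
integrable ergodic cocycle in $\Gamma$ can be put in this form, by taking the
law of the two-sided extension of its sequence of increments. By Kingman's
theorem, $\frac1n d(y,y_n)$ converges almost surely to a constant $A$. A
geodesic ray $\gamma$ \emph{tracks} the path if $d(y_n,\gamma(An))=o(n)$.

In complete, uniformly convex spaces of nonpositive curvature in Busemann's
sense, Karlsson and Margulis \cite{k-margulis} found a tracking ray for every
such process with $A>0$. For the Teichm\"uller metric, the closest earlier
results are the following.

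\begin{enumerate}
\item For independent steps generating a non-elementary group, Kaimanovich and
Masur \cite{k-masur} proved convergence to a uniquely ergodic foliation. Duchin
\cite[Theorem B]{duchin} obtained tracking at the times when the limiting ray
is thick, and Tiozzo \cite{tiozzo} obtained it at all times. Higher moments
give better error terms \cite{choi}. Tiozzo notes that his argument allows
dependent steps if convergence to the boundary, with an equivariant choice of
geodesic lines, is assumed.
\item For independent steps with arbitrary support, Horbez \cite{horbez} showed
that every curve has an exponential growth rate, governed by a decomposition
into subsurfaces. This extends Thurston's spectral theorem for one mapping
class \cite{thurston}.
\item For general $\PP$, Karlsson \cite{karlsson} found a random measured
foliation such that the curves crossing it grow at the top rate, and he raised
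the possibility of a finer statement. See \cite{k-moh} for a recent account and
further results on the top exponent.
\end{enumerate}

We obtain the whole spectrum for general $\PP$. Call an object $\Phi(\omega)$
on the surface \emph{equivariant} if it depends measurably on $\omega$ and
$\Phi(L\omega)=\omega_0^{-1}\Phi(\omega)$ almost surely.

\begin{thmb}
There are an integer $k\ge0$ and constants $\lambda_1\ge\dots\ge\lambda_k>0$
such that for $\PP$-a.e.\ $\omega$ there exist
\begin{itemize}
\item disjoint subsurfaces $Y_1,\dots,Y_k$,
\item uniquely ergodic laminations $\mu_j^+,\mu_j^-$, each filling $Y_j$, with
$i(\mu_j^+,\mu_j^-)>0$,
\item a homogeneous function $Q:\ML\to[0,\infty)$ which vanishes exactly on the
laminations supported in $Y_1\cup\dots\cup Y_k$,
\end{itemize}
for which, as $n\to\pm\infty$ and uniformly in $\alpha\in\ML$,
\begin{equation}\label{main}
\nm{\alpha}_{y_n}=e^{o(|n|)}\Bigl(Q(\alpha)+\sum_{j=1}^k
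\bigl[e^{\lambda_jn}\,i(\alpha,\mu_j^+)+e^{-\lambda_jn}\,i(\alpha,\mu_j^-)\bigr]\Bigr).
\end{equation}
The unordered family of quadruples $(\lambda_j,Y_j,[\mu_j^+],[\mu_j^-])$ is
equivariant. We have $A=\lambda_1$ if $k\ge1$, and $A=0$ if $k=0$. For every
$\alpha\ne0$,
\begin{equation}\label{rates}
\lim_{n\to+\infty}\frac{\log\nm{\alpha}_{y_n}}{n}=
\begin{cases}
\max\{\lambda_j: i(\alpha,\mu_j^+)>0\}&\text{if some } i(\alpha,\mu_j^+)>0,\\
-\min\{\lambda_j: c_j>0\}&\text{if }\alpha=\sum c_j\mu_j^+,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
\end{thmb}

Up to a bounded factor, $\nm{\alpha}_{y_n}$ is the length of $u_n^{-1}\alpha$
in the fixed hyperbolic metric $y$. So a curve grows at the largest rate
$\lambda_j$ among the subsurfaces it meets, and subexponentially if it meets
none.

\begin{thmc}
Suppose $A>0$, and let $\Delta=\max_j\min\{\lambda_j,\,A-\lambda_j\}$. For
$\PP$-a.e.\ $\omega$, every Teichm\"uller ray $\gamma$ satisfies
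$$\liminf_{n\to\infty}\frac1n d(y_n,\gamma(An))\ge\Delta,$$
and the limit exists and equals $\Delta$ when $\gamma$ has vertical foliation
$\sum_{\lambda_j\ge A/2}\mu_j^+$. In particular, a tracking ray exists if and
only if $\lambda_1=\dots=\lambda_k$. In that case the tracking rays are exactly
those with vertical foliation $\sum c_j\mu_j^+$, where all $c_j>0$.
\end{thmc}

\begin{corollary}\label{irred}
Suppose $A>0$. If there is no equivariant nonempty multicurve, or if
$3g-3+p\le2$, then almost surely exactly one ray from $y$ tracks the path.
\end{corollary}

Non-elementary random walks have no equivariant multicurve, so the corollary
extends the tracking theorems of Duchin and Tiozzo. With dependent steps, a
hypothesis on the group generated is not enough. On every closed surface of
genus at least two there is a $1$-dependent process with $A>0$, whose finitely
many steps generate $\Gamma$, and which no ray tracks. Both assertions are
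verified at the end of \S\ref{s:assemble}.

The main difficulty is to show that a lamination contracted in the future and
one contracted in the past cannot be two measures on the same support. For a
non-elementary random walk this follows from the independence of past and
future. Here it comes from a covering argument (Lemma~\ref{blocks} and
Proposition~\ref{key}).

\section{Length comparison in the Teichm\"uller metric}

No probability is involved in this section. The letter $C$ denotes positive
constants which may change from line to line.

\subsection{Background}

We identify measured laminations with measured foliations \cite{levitt}, and
also regard them as invariant measures on the space of geodesics of the
universal cover, with the weak$^*$ topology \cite{bonahon}. The projectivization
$\PML$ is compact and $i$ is continuous. Hyperbolic length at $x$ is written
$\ell_x$. For a subsurface $W$, the laminations supported in $W$ form a closed
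cone $\ML(W)$. It does not contain the boundary curves of $W$, and it is
$\{0\}$ when $W$ is a pair of pants.

\begin{fact}\label{ext}
The function $\nm{\alpha}_x$ is continuous in $(x,\alpha)$, homogeneous of
degree one in $\alpha$, and positive for $\alpha\neq0$. By Kerckhoff
\cite{kerckhoff} and Gardiner--Masur \cite{gm}, respectively,
$$e^{d(x,x')}=\max_{\alpha\ne0}\frac{\nm{\alpha}_x}{\nm{\alpha}_{x'}},
\qquad
\nm{\alpha}_x=\max_{\beta\ne0}\frac{i(\alpha,\beta)}{\nm{\beta}_x}.$$
The second formula shows that a summand of $\alpha$ has norm at most
$\nm{\alpha}_x$, and it contains Minsky's inequality
\begin{equation}\label{minsky}
i(\alpha,\beta)\le\nm{\alpha}_x\nm{\beta}_x.
\end{equation}
Also $\ell_x(\alpha)\le C(S)\nm{\alpha}_x$, and
$\nm{c}_x^2\le\frac12\ell_x(c)e^{\ell_x(c)/2}$ for a curve $c$ \cite{maskit}.
\end{fact}

\begin{fact}\label{geod}
A unit-speed geodesic $\gamma$ is determined by a unit-area quadratic
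differential $q$ at $\gamma(0)$. Its flat structure $q_t$ at time $t$ is
obtained by scaling horizontally by $e^t$ and vertically by $e^{-t}$. The
vertical and horizontal foliations $F,H$ of $q$ satisfy
$\nm{F}_{\gamma(t)}=e^{-t}$ and $\nm{H}_{\gamma(t)}=e^{t}$. Up to scale, each
$F\ne0$ is the vertical foliation of exactly one ray from a given point
\cite{hm}. The map $q\mapsto(F,H)$ is a homeomorphism from the bundle of nonzero
quadratic differentials onto the set of pairs with
$i(\alpha,F)+i(\alpha,H)>0$ for all $\alpha\ne0$ \cite{gm}; the area of $q$ is
$i(F,H)$.
\end{fact}

\begin{fact}[Masur's criterion \cite{masur92}]\label{criterion}
If a ray has minimal vertical foliation, and returns to a compact subset of
moduli space at arbitrarily large times, then that foliation is uniquely
ergodic.
\end{fact}

\begin{fact}[See \cite{cb,flp,levitt}]\label{lam}
Call $\mu\ne0$ \emph{ergodic} if it is not a sum of two nonzero,
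nonproportional measured laminations. Every measured lamination is a finite sum
of ergodic ones, each of which has minimal support; in particular no leaf
spirals onto a closed geodesic. A set of nonproportional ergodic laminations
with pairwise intersection number zero is finite. An ergodic $\mu$ which is not
a weighted curve fills a unique subsurface $Y(\mu)$, which is not a pair of
pants. If $i(\alpha,\mu)=0$, then each minimal component of $\alpha$ either
equals $\supp\mu$ or is disjoint from $Y(\mu)$.
\end{fact}

\begin{fact}\label{fill}
Let $B$ be a finite set of curves in a subsurface $W$ which fill $W$, and write
$i(\cdot,B)=\sum_{b\in B}i(\cdot,b)$. For all $\beta\in\ML(W)$ and $x\in\TT$,
$$\nm{\beta}_x\le2\,i(\beta,B)\sum_{b\in B}\nm{b}_x.$$
Indeed, the graph $\bigcup B$ cuts a curve $\beta\subset W$ into $i(\beta,B)$
simple arcs. Each lies in a disk, a punctured disk or a boundary annulus, and
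can be pushed into the graph so as to run over any edge at most twice. Thus
$i(\alpha,\beta)\le2\,i(\beta,B)\,i(\alpha,B)$ for all curves $\alpha$ on $S$.
This extends to laminations by continuity, and Fact~\ref{ext} gives the claim.
\end{fact}

\subsection{A sharp thin triangle theorem}\label{s:tri}

\begin{proof}[Proof of Theorem A]
The lower bound is the triangle inequality. For the upper bound, let $F,H$ be
the foliations of the unit-area differential at $w$ which directs the geodesic
from $y$ to $z$. The pairs consisting of a unit-area differential over the
$\epsilon$-thick part and a lamination of norm one form a compact set modulo
$\Gamma$. By Fact~\ref{geod}, there is therefore $C=C(S,\epsilon)$ with
$$\nm{\alpha}_w\le e^C\max\{i(\alpha,F),\,i(\alpha,H)\}
\qquad\text{for all }\alpha\in\ML.$$
Now $\nm{F}_x\le e^{d(x,z)}\nm{F}_z=e^{d(x,z)-d(w,z)}\le e^D$, and similarly
$\nm{H}_x\le e^D$. By \eqref{minsky}, $\nm{\alpha}_w\le e^{C+D}\nm{\alpha}_x$
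for all $\alpha$. Kerckhoff's formula finishes the proof.
\end{proof}

\subsection{Twisting, and lengths along a ray}

When the contracted laminations do not fill $S$, we must also account for
twisting about the boundaries of their subsurfaces. We use Minsky's twisting
numbers, and Lemma~\ref{twist} is a version of his estimates
\cite{minsky-product}.

Fix a curve $c$ and $x\in\TT$. Identify the universal cover of $x$ with the
upper half-plane so that $c$ is represented by $z\mapsto e^{\ell_x(c)}z$. A
geodesic $b$ crossing the imaginary axis has endpoints $-u<0<v$, and we put
$$\tw_x(b)=\frac{\log(v/u)}{\ell_x(c)}.$$
Geodesics for different $x$ are identified through their endpoints. A
lamination $\alpha$ induces a measure $\alpha_c$, of total mass $i(\alpha,c)$,
on the set of such $b$ modulo the translation. Let $w_c(\alpha)\geq0$ be the
weight of $c$ as a component of $\alpha$, and define
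$$\tau_{x,c}(\alpha)=w_c(\alpha)+\int\bigl(1+|\tw_x(b)|\bigr)\,d\alpha_c(b).$$
If $|\tw_x-\tw_{x'}|\le D$ everywhere, then $\tau_{x,c}$ and $\tau_{x',c}$ agree
up to a factor of $1+D$.

\begin{lemma}\label{twist}
\leavevmode
\begin{enumerate}
\item[(a)] $|\tw_{x'}-\tw_x|\le1+\pi e^{2d(x,x')}/\ell_{x'}(c)$.
\item[(b)] If $\ell_x(c)\le M$, then
$\tau_{x,c}(\alpha)\le C(S,M)\,\nm{\alpha}_x/\ell_x(c)$.
\item[(c)] If $\alpha_m\to\alpha$ and $w_c(\alpha)>0$, then
$\liminf\tau_{x,c}(\alpha_m)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\ell_x(c)$, $\ell'=\ell_{x'}(c)$ and $K=e^{2d(x,x')}$. The
Teichm\"uller map lifts to a $K$-quasiconformal map $f$ of the half-plane,
fixing $0$ and $\infty$, with $f(e^\ell z)=e^{\ell'}f(z)$. If
$m=\lfloor\tw_x(b)\rfloor$, then $e^{m\ell}u\le v\le e^{(m+1)\ell}u$, so
$\log(f(v)/f(u))\in[m\ell',(m+1)\ell']$. The Beurling--Ahlfors estimate
\cite[Chapter IV]{ahlfors} gives $e^{-\pi K}\le f(u)/|f(-u)|\le e^{\pi K}$.
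This proves (a).

Choose $r=r(M)>0$ so small that the open $r$-neighborhood $V$ of $c$ is an
embedded collar. Decreasing $r$, we may assume that a geodesic at distance in
$(0,r)$ from the axis projects to a segment of the axis longer than $M$, and so
crosses its own translate. Then $\alpha\cap V$ consists of $c$, if it is a
leaf, and of arcs crossing $c$. A crossing geodesic $b$ spends length
$$2\operatorname{arcsinh}\bigl(\sinh r\cdot\cosh(\ell\tw_x(b)/2)\bigr)$$
within distance $r$ of the axis. Hence the length of $\alpha$ in $V$ is
comparable, with constants depending on $M$, to
$\ell\,w_c(\alpha)+\int(1+\ell|\tw_x|)\,d\alpha_c$. This quantity lies between
$\min\{1,\ell\}\,\tau_{x,c}(\alpha)$ and $\max\{1,\ell\}\,\tau_{x,c}(\alpha)$.
Part (b) follows from $\ell_x(\alpha)\le C\nm{\alpha}_x$. Part (c) follows
because length in the open set $V$ is lower semicontinuous on $\ML$.
\end{proof}

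The next estimates are standard in substance; compare \cite{rafi05,lm}. We
include direct proofs of the forms we need.

\begin{lemma}\label{ray}
Let $\gamma$ be a ray with vertical foliation $F$. The following hold for
$t\ge0$, with constants independent of $t$.
\begin{enumerate}
\item[(a)] If $c$ is a curve with $i(c,F)=0$ which is not a component of $F$,
then $\nm{c}_{\gamma(t)}\le C$ and $\ell_{\gamma(t)}(c)\ge C^{-1}(1+t)^{-1}$.
\item[(b)] If $W$ is a subsurface disjoint from the lamination $F$, then
$\nm{\beta}_{\gamma(t)}\le C\nm{\beta}_y$ for all $\beta\in\ML(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the set of zeros and punctures, and let $G$ be the union of $Z$ and
the vertical saddle connections. The flat geodesic representative of $c$, taken
in the completed surface, has horizontal variation $i(c,F)=0$. It is not a
nonsingular closed leaf, so it lies in $G$.

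Let $U_t(r)$ be the $r$-neighborhood of $G$ for the sup norm in the flat
coordinates of $q_t$. Fix $r$ so small that $U_0(r)$ is a regular neighborhood.
The Teichm\"uller map pulls $U_t(e^{-t}r)$ back to the regular neighborhood
inside $U_0(r)$ with horizontal radius $e^{-2t}r$ and vertical radius $r$. So
$U_t(e^{-t}r)$ is regular too. The edges of $G$ have been scaled by $e^{-t}$,
and hence $U_t(e^{-t}r)$ is a rescaled copy of $U_0(r)$. The extremal length of
$c$ at $\gamma(t)$ is thus at most its extremal length in $U_0(r)$ with the
punctures removed. This is the upper bound in (a).

For the lower bound, let $s=s(t)\ge e^{-t}s(0)$ be the $q_t$-length of $c$, and
consider the conformal metric
$$\rho=|q_t|^{1/2}\big/\max\{s,\dist(\cdot,Z)\}.$$
The flat $R$-neighborhood of $Z$ has area at most $\min\{1,CR^2\}$. Summing over
dyadic scales shows that $\rho$ has area at most $C(1+t)$. Let $\sigma$ be a
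loop homotopic to $c$, and let $R$ be the largest value on $\sigma$ of the
denominator of $\rho$. We claim that $\sigma$ has flat length at least $R$.
This is clear if $R=s$. Otherwise some point of $\sigma$ is the center of an
immersed Euclidean disk of radius $R$. If $\sigma$ were shorter than $R$, it
would straighten in this disk to a nonsingular geodesic loop. The holonomy of
that loop is $\pm1$, and it cannot be $-1$, since the loop would then reverse
direction at its midpoint. So the loop would be a nonsingular closed geodesic,
necessarily vertical, and $c$ would be a component of $F$. This proves the
claim. Hence $\sigma$ has $\rho$-length at least $1$, and
$\nm{c}_{\gamma(t)}^2\ge C^{-1}(1+t)^{-1}$. Since $\ell_{\gamma(t)}(c)$ is
bounded above, Fact~\ref{ext} converts this into the stated bound.

For (b), apply (a) to finitely many curves filling $W$, and use
Fact~\ref{fill}.
\end{proof}

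\subsection{Covering a lamination by short transversals}

Let $\Lambda$ be the support of a measured lamination. The leaves of its lift
to the universal cover, viewed as pairs of endpoints, do not depend on the
hyperbolic metric.

\begin{definition}
For $x\in\TT$, an \emph{$x$-block} of $\Lambda$ is the set of lifted leaves
which meet a given compact geodesic segment of length at most $1$ in the
universal cover of $x$, provided that this set is nonempty.
\end{definition}

A block has a first leaf $l$ and a last leaf $l'$, and it consists of these and
the leaves separating them. If $l\ne l'$, it is therefore the set of leaves
meeting \emph{any} geodesic segment from $l$ to $l'$, in \emph{any} hyperbolic
metric. A single leaf is a block in every metric.

Call a compact set $K\subset\ML\setminus\{0\}$ \emph{regular} if
$\mu\mapsto\supp\mu$ is continuous on $K$ for the Hausdorff topology. The point
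of the next lemma is that the number two in (c) does not depend on $d(x,x')$.

\begin{lemma}\label{blocks}
There is $C_0=C_0(y)\ge1$ such that the following hold.
\begin{enumerate}
\item[(a)] For $x\in\Gamma y$ and $\nu\ne0$, the supremum of $\nu(I)$ over the
$x$-blocks $I$ of $\supp\nu$ lies between $C_0^{-1}\nm{\nu}_x$ and
$C_0\nm{\nu}_x$.
\item[(b)] Every $x'$-block is a union of at most $C_0e^{2d(x,x')}$ $x$-blocks.
\item[(c)] Given $x,x'$ and a regular compact set $K$, there is $r>0$ such that,
for all $\mu\in K$, every $x'$-block $I$ of $\supp\mu$ with $\mu(I)<r$ is a
union of at most two $x$-blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may take $x=y$. All supports lie in one compact part of the surface $y$.
Each leaf of a block spends length at least $2$ in a ball of radius $2$
centered over that compact part, and the ball maps to $y$ with bounded
multiplicity. So $\nu(I)\le C\ell_y(\nu)\le C\nm{\nu}_y$. Conversely, cut a
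fixed filling system $B$ of closed geodesics into segments of length at most
$1$. This gives $i(\nu,B)\le C\sup_I\nu(I)$, and Fact~\ref{fill} applies.

(b) Two geodesics at distance $\delta>0$ cut off two disjoint arcs of the circle
at infinity. Let $E(\delta)$ be the extremal distance between these arcs in the
disk. It is finite and increasing in $\delta$. In the strip model
$|\operatorname{Im}z|<\pi/2$, the two geodesics bound a $\delta\times\pi$
rectangle, so $E(\delta)\ge\delta/\pi$. By quasi-invariance of extremal
distance, leaves at $x'$-distance at most $1$ are at $x$-distance at most
$\pi E(1)e^{2d(x,x')}$. (Leaves with a common endpoint are at distance zero in
both metrics.) Join the first and last leaves of the block by a nearly shortest
$x$-geodesic segment, and subdivide it.

(c) Suppose not. Then there are $\mu_m\in K$ and $x'$-blocks $I_m$ of
$\supp\mu_m$, with $\mu_m(I_m)\to0$, none of which is a union of at most two
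$x$-blocks. Apply deck transformations and pass to a subsequence so that
$\mu_m\to\mu\in K$ and the first and last leaves converge: $l_m\to l$ and
$l_m'\to l'$. By regularity, $l$ and $l'$ are lifted leaves of $\supp\mu$.

Now work in the metric $x$. Choose $z\in l$ and $z'\in l'$, with $z=z'$ if
$l=l'$. Choose $z_m\in l_m$ and $z_m'\in l_m'$ converging to them. Then $I_m$ is
the set of leaves meeting $\sigma_m=[z_m,z_m']$. If $l=l'$, then $I_m$ is
eventually a single $x$-block; so $l\ne l'$.

Suppose a lifted leaf of $\supp\mu$ met the open segment $(z,z')$. It would
cross transversely, and all geodesics in some open neighborhood $O$ of it would
cross $\sigma_m$ for all large $m$. Then
$\liminf\mu_m(I_m)\ge\liminf\mu_m(O)\ge\mu(O)>0$, which is false. So $(z,z')$
misses the lift of $\supp\mu$. By Hausdorff convergence, for large $m$ the lift
of $\supp\mu_m$ meets $\sigma_m$ only within distance $1$ of its endpoints.
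Thus $I_m$ is a union of two $x$-blocks, a contradiction.
\end{proof}

\section{Application to stationary products}

We first collect the laminations that the product contracts exponentially in
the future or in the past. Next we show that they come in transverse pairs on
disjoint subsurfaces, and that nothing grows exponentially in the remaining
subsurfaces. Finally we compare extremal length with a function built from
these data, both along the sample path and along rays.

\subsection{Setup and ergodic ingredients}

Abbreviate $\nm{\alpha}_n=\nm{\alpha}_{y_n}=\nm{u_n^{-1}\alpha}_y$. Statements
involving $\omega$ are meant almost surely. An equivariant object satisfies
$\Phi(L^n\omega)=u_n^{-1}\Phi(\omega)$ for all $n\in\Z$. The moment condition
gives $d(y_n,y_{n+1})=o(|n|)$. The surfaces $y_n$ are all isometric, so the
hyperbolic and extremal lengths of curves on them have a common positive lower
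bound.

We use two results which hold for any ergodic probability-preserving map $L$.

\begin{lemma}[Karlsson--Margulis {\cite[Proposition 4.2]{k-margulis}}]\label{km}
Suppose that $a(n+m,\omega)\le a(m,\omega)+a(n,L^m\omega)$, that $a(1,\cdot)$ is
integrable, and that $\bar a=\lim\frac1n\int a(n,\cdot)$ is finite. For each
$\delta>0$ and a.e.\ $\omega$, there are $n_0$ and infinitely many $m$ such that
$$a(m,\omega)-a(m-n,L^n\omega)\ge(\bar a-\delta)n
\qquad\text{for }n_0\le n\le m.$$
\end{lemma}

\begin{lemma}[See Tiozzo {\cite[\S2]{tiozzo}}]\label{tempered}
If $R:\Omega\to[0,\infty)$ is measurable and $R\circ L-R$ is integrable, then
$R(L^n\omega)=o(n)$ almost surely.
\end{lemma}

Tiozzo applies this lemma to the distance from the basepoint to an equivariant
geodesic. We follow his idea, applying it to a ratio of lengths instead.

\smallskip
\emph{Labeling.} An equivariant finite set has almost surely constant
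cardinality. The pairs consisting of $\omega$ and an ordering of the set, with
uniform measure on the orderings, form an invertible finite extension of
$(\Omega,\PP,L)$. It has finitely many ergodic components, and each projects
onto $\PP$. After replacing $\Omega$ by one of them, each member of the set is
individually equivariant. We call this \emph{labeling} the set, and keep the
notation $(\Omega,\PP,L)$. The law of the path $(y_n)$ is unchanged.

\smallskip
\emph{Exponents.} Let $[\mu]\in\PML$ be equivariant. Then
$\log(\nm{\mu}_n/\nm{\mu}_0)$ is a Birkhoff sum of the function
$\log(\nm{\mu}_1/\nm{\mu}_0)$, whose absolute value is at most $d(y,y_1)$. So
there is a constant $\chi(\mu)$ with
\begin{equation}\label{chi}
\log\nm{\mu}_n=\chi(\mu)\,n+o(|n|)\qquad(n\to\pm\infty).
\end{equation}
If $\mu$ is a curve, the left side is bounded below in both directions of time.
Hence \emph{an equivariant curve has exponent zero}.

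\subsection{Topological ingredients}

\begin{definition}
A lamination $\mu\ne0$ is \emph{stable} for $\omega$ if
$\limsup_{n\to+\infty}\frac1n\log\nm{\mu}_n<0$, and \emph{unstable} if
$\limsup_{n\to+\infty}\frac1n\log\nm{\mu}_{-n}<0$. Let $\Phi^+(\omega)$ and
$\Phi^-(\omega)$ be the sets of projective classes of stable and of unstable
ergodic laminations, respectively.
\end{definition}

By \eqref{minsky}, two stable laminations have intersection number zero, and so
do two unstable ones. Thus $\Phi^\pm(\omega)$ are finite, by Fact~\ref{lam}. The
nonergodic laminations are a continuous image of a $\sigma$-compact set of
pairs, so the graphs of $\Phi^\pm$ are Borel. By the Lusin--Novikov theorem
these finite sets depend measurably on $\omega$. They are equivariant, and we
label them. Then $\chi<0$ on $\Phi^+$ and $\chi>0$ on $\Phi^-$. In particular,
neither set contains a curve.

The next proposition plays the role that Markov partitions play for a single
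homeomorphism preserving an arational foliation \cite[Expos\'e 9]{flp}. As in
the usual proof of Ruelle's entropy inequality, a constant loss per step is
made negligible by taking long steps.

\begin{proposition}\label{key}
Let $[\mu]$ and $[\nu]$ be equivariant, with $\supp\mu=\supp\nu$ almost surely.
If $\chi(\mu)<0$, then $\chi(\nu)\le0$. Consequently, almost surely no member of
$\Phi^+$ has the same support as a member of $\Phi^-$.
\end{proposition}

\begin{proof}
Normalize $\nm{\mu(\omega)}_0=\nm{\nu(\omega)}_0=1$, so that
$\mu(L^n\omega)=u_n^{-1}\mu(\omega)/\nm{\mu(\omega)}_n$. Fix $N\ge1$ and put
$h(\omega)=\log C_0+2d(y,y_N)$, a nonnegative integrable function.

The support map on $\ML\setminus\{0\}$ is lower semicontinuous, hence Borel. By
Lusin's theorem, $\mu(\omega)$ lies in a regular compact set with probability
as close to one as we wish. So we can choose a regular compact set $K$ and a
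finite set $E\subset\Gamma$ such that
$$G=\{\omega:\mu(\omega)\in K,\ u_N(\omega)\in E\}
\qquad\text{satisfies}\qquad\int_{G^c}h\,d\PP\le1.$$
Let $r>0$ satisfy Lemma~\ref{blocks}(c) for $K$ and all the pairs
$(x,x')=(y,fy)$ with $f\in E$.

Fix $\delta\in(0,1)$. Since $\chi(\mu)<0$, equation \eqref{chi} shows that for
all large $m$,
\begin{equation}\label{small}
C_0\nm{\mu}_{mN}<r\nm{\mu}_{jN}\qquad\text{for }0\le j\le(1-\delta)m.
\end{equation}
Let $I$ be any $y_{mN}$-block of the common support. Write it as a union of
$y_{(m-1)N}$-blocks, write each of those as a union of $y_{(m-2)N}$-blocks, and
continue down to $y_0$. Every block that occurs is a subset of $I$, and so has
$\mu$-measure at most $C_0\nm{\mu}_{mN}$.

By Lemma~\ref{blocks}(b), the passage from $y_{(j+1)N}$ to $y_{jN}$ can be made
so as to multiply the number of blocks by at most $\exp h(L^{jN}\omega)$. If
$j\le(1-\delta)m$ and $L^{jN}\omega\in G$, a factor of two suffices. To see
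this, apply $u_{jN}^{-1}$: by \eqref{small}, the blocks then have
$\mu(L^{jN}\omega)$-measure less than $r$, and Lemma~\ref{blocks}(c) applies.

Each $y_0$-block has $\nu$-measure at most $C_0$. Taking the supremum over $I$
and using Lemma~\ref{blocks}(a), we obtain
$$\log\nm{\nu}_{mN}\le2\log C_0+m\log2+\sum_{0\le j<m}(h1_{G^c})(L^{jN}\omega)
+\sum_{(1-\delta)m<j<m}h(L^{jN}\omega).$$
Divide by $m$ and apply Birkhoff's theorem to $L^N$. This map need not be
ergodic, but integrating the resulting inequality over $\Omega$ gives
$$N\chi(\nu)\le\log2+\int_{G^c}h\,d\PP+\delta\int h\,d\PP.$$
Letting $\delta\to0$ yields $N\chi(\nu)\le\log2+1$. As $N$ is arbitrary,
$\chi(\nu)\le0$.

For the last assertion, the event that two labeled laminations have the same
support is invariant, so it has probability zero or one.
\end{proof}

Let $\CC(\omega)$ be the set of boundary curves of the subsurfaces $Y(\mu)$, for
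$[\mu]\in\Phi^+\cup\Phi^-$. It serves as a reduction system. (Kida \cite{kida}
constructs reduction systems for measured groupoids by other means, with no
reference to growth rates.)

\begin{lemma}\label{multicurve}
The curves of $\CC$ are disjoint, and each $Y(\mu)$ with
$[\mu]\in\Phi^+\cup\Phi^-$ is a component of $S\setminus\CC$.
\end{lemma}

\begin{proof}
Label $\CC$. Each $c\in\CC$ then has exponent zero, so
$i(c,\mu)\le\nm{c}_n\nm{\mu}_n$ tends to zero in one of the two directions of
time. Thus $i(c,\mu)=0$, and $c$ is disjoint from $Y(\mu)$ by Fact~\ref{lam}. In
particular $c$ crosses no boundary curve of $Y(\mu)$. Both claims follow.
\end{proof}

Call the components of $S\setminus\CC$ other than pairs of pants the
\emph{pieces}, and label them.

\begin{proposition}\label{pieces}
Each piece $W$ is almost surely of the first, or almost surely of the second,
of the following types.
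\begin{enumerate}
\item \emph{Neutral:} $\nm{\beta}_n=e^{o(|n|)}\nm{\beta}_0$ as $n\to\pm\infty$,
uniformly in $\beta\in\ML(W)$.
\item \emph{Active:} $W$ contains exactly one $[\mu^+]\in\Phi^+$ and exactly one
$[\mu^-]\in\Phi^-$. Both fill $W$ and are uniquely ergodic,
$i(\mu^+,\mu^-)>0$, and $\chi(\mu^\pm)=\mp\lambda$ for a constant $\lambda>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\ge0$ put
$$a^\pm(n,\omega)=\max_{0\ne\beta\in\ML(W)}
\log\frac{\nm{\beta}_0}{\nm{\beta}_{\pm n}}.$$
These are subadditive cocycles over $L^{\pm1}$, bounded in absolute value by
$d(y,y_{\pm n})$. Let $A^\pm$ be their almost sure growth rates. The functions
$$\max_{0\ne\beta\in\ML(W)}\log\frac{\nm{\beta}_{\pm n}}{\nm{\beta}_0}
=a^\mp(n,L^{\pm n}\omega)$$
are also subadditive over $L^{\pm1}$. They have the same integrals as
$a^\mp(n,\cdot)$, so by Kingman's theorem their growth rates are $A^\mp$. If
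$A^+\le0$ and $A^-\le0$, these four limits show that $W$ is neutral.

Suppose $A^+>0$. We extract a stable lamination by a limiting argument in the
manner of \cite{k-margulis}; for $W=S$ its existence also follows from
\cite{karlsson}. Apply Lemma~\ref{km} to $a^+$ with $\delta=A^+/2$. For each $m$
that it provides, let $\beta_m$ realize $a^+(m,\omega)$, with
$\nm{\beta_m}_0=1$. For $n_0\le n\le m$,
$$\log\nm{\beta_m}_n\le a^+(m-n,L^n\omega)+\log\nm{\beta_m}_m
=a^+(m-n,L^n\omega)-a^+(m,\omega)\le-\tfrac12A^+n.$$
Any accumulation point of the $\beta_m$ is a stable lamination in $W$, and so is
each of its ergodic summands. Let $\mu^+$ be one of these. It fills $W$ by
Lemma~\ref{multicurve}. For a curve $b$ in $W$, the norm
$\nm{b}_n\ge i(b,\mu^+)/\nm{\mu^+}_n$ grows exponentially as $n\to+\infty$, and
hence $A^->0$. The same reasoning applies with time reversed.

So if $W$ is not neutral, then both $A^\pm$ are positive, and $W$ is filled by
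some labeled $[\mu^+]\in\Phi^+$ and by some labeled $[\mu^-]\in\Phi^-$. Their
supports differ, by Proposition~\ref{key}. Fact~\ref{lam} then gives
\begin{equation}\label{bind}
i(\beta,\mu^+)+i(\beta,\mu^-)>0\qquad\text{for all }0\ne\beta\in\ML(W),
\end{equation}
and in particular $i(\mu^+,\mu^-)>0$. The sequence
$i(\mu^+,\mu^-)/(\nm{\mu^+}_n\nm{\mu^-}_n)$ is positive and stationary. By
Poincar\'e recurrence it can tend neither to $0$ nor to $\infty$, so
$\chi(\mu^+)+\chi(\mu^-)=0$.

It remains to prove unique ergodicity. Normalize $\nm{\mu^+}_0=1$ and
$i(\mu^+,\mu^-)=1$, and regard $W$ as a punctured surface. By \eqref{bind} and
Fact~\ref{geod}, the pairs $(e^t\mu^+,e^{-t}\mu^-)$ define a geodesic $X_t$ in
the Teichm\"uller space of $W$. Let $s(\omega)>0$ be the hyperbolic systole of
$X_0$; it is a measurable function. The normalized pair at $L^n\omega$ is
$u_n^{-1}(e^{t_n}\mu^+,e^{-t_n}\mu^-)$, where $t_n=-\log\nm{\mu^+}_n$. So
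$s(L^n\omega)$ is the systole of $X_{t_n}$, and $t_n\to\pm\infty$ as
$n\to\pm\infty$. By Poincar\'e recurrence and Mumford compactness, both ends of
the geodesic return to a compact subset of moduli space. By
Fact~\ref{criterion}, $\mu^+$ and $\mu^-$ are uniquely ergodic. Finally, any
member of $\Phi^\pm$ in $W$ has zero intersection with $\mu^\pm$, so it has the
same support and equals $[\mu^\pm]$.
\end{proof}

\subsection{Assembling the ingredients}\label{s:assemble}

Let $Y_1,\dots,Y_k$ be the active pieces, with laminations $\mu_j^\pm$ and
exponents $\lambda_1\ge\dots\ge\lambda_k$. A neutral piece contains no stable or
unstable lamination, so $\Phi^\pm=\{[\mu_1^\pm],\dots,[\mu_k^\pm]\}$. The
unordered family of these data is thus determined by the original sequence of
steps, and is equivariant on the original probability space.

\begin{proof}[Proof of Theorem B]
For $x\in\TT$ define
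\begin{align*}
Q_x(\alpha)&=\sum_{W\text{ neutral}}\ \max_{0\ne\beta\in\ML(W)}
\frac{i(\alpha,\beta)}{\nm{\beta}_x}+\sum_{c\in\CC}\tau_{x,c}(\alpha),\\
N_x(\alpha)&=Q_x(\alpha)+\sum_{j=1}^k
\left[\frac{i(\alpha,\mu_j^+)}{\nm{\mu_j^+}_x}
+\frac{i(\alpha,\mu_j^-)}{\nm{\mu_j^-}_x}\right],
\end{align*}
and set $Q=Q_y$. Every nonzero lamination in a piece crosses some curve in that
piece. So $Q(\alpha)=0$ exactly when $\alpha$ neither crosses nor contains a
curve of $\CC$ and has no component in a neutral piece. This means that
$\alpha$ is supported in $\bigcup Y_j$.

\smallskip
\emph{Step 1: $N_y$ is comparable to $\nm{\cdot}_y$}, with constants depending
on $\omega$. The upper bound follows from \eqref{minsky} and
Lemma~\ref{twist}(b). If the lower bound failed, there would be
$\alpha_m\to\alpha\ne0$ with $N_y(\alpha_m)\to0$. Since
$\tau_{y,c}\ge i(\cdot,c)$, the limit $\alpha$ would have zero intersection with
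$\CC$. It would also have zero intersection with all $\mu_j^\pm$ and with all
laminations in neutral pieces. By \eqref{bind}, $\alpha$ would be supported on
$\CC$. This contradicts Lemma~\ref{twist}(c).

\smallskip
\emph{Step 2: the comparison degrades subexponentially along the path.} By Step
1,
$$R(\omega)=\sup_{\alpha\ne0}\left|\log\frac{N_y(\alpha)}{\nm{\alpha}_y}\right|$$
is finite. It is measurable: there are countably many possibilities for $\CC$
and the types of the pieces, and for each of them $R$ is a lower semicontinuous
function of the $[\mu_j^\pm]$. By equivariance, $R(L^n\omega)$ is the same
supremum with $y_n$ in place of $y$. By Fact~\ref{ext} and
Lemma~\ref{twist}(a), replacing $y$ by $y_1$ changes each term of $N_y$ by a
factor of at most $Ce^{2d(y,y_1)}$, where $C$ depends only on the systole of
$y$. Hence
$$|R(L\omega)-R(\omega)|\le\log C+3d(y,y_1).$$
Lemma~\ref{tempered}, applied to $L$ and to $L^{-1}$, now gives
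$\nm{\alpha}_n=e^{o(|n|)}N_{y_n}(\alpha)$, uniformly in $\alpha$.

\smallskip
\emph{Step 3: evaluation of $N_{y_n}$.} By \eqref{chi},
$\nm{\mu_j^\pm}_n=e^{\mp\lambda_jn+o(|n|)}$. By Proposition~\ref{pieces}, the
neutral terms of $Q_{y_n}$ and of $Q$ agree up to a uniform factor
$e^{o(|n|)}$. For $c\in\CC$, summing Lemma~\ref{twist}(a) along the path gives
$$|\tw_{y_n}-\tw_y|\le C\sum_{|m|\le|n|}e^{2d(y_m,y_{m+1})}=e^{o(|n|)}.$$
So the same is true of the twisting terms. This proves \eqref{main}.

\smallskip
For $n\ge0$, the expression in parentheses in \eqref{main} is at most
$e^{\lambda_1n}$ times its value at $n=0$, and that value is comparable to
$\nm{\alpha}_y$ by Step 1. Kerckhoff's formula gives $A\le\lambda_1$, and taking
$\alpha=\mu_1^-$ gives equality. When $k=0$, the same argument gives $A=0$.

The first case of \eqref{rates} is immediate from \eqref{main}. Suppose that all
$i(\alpha,\mu_j^+)$ vanish. If $Q(\alpha)>0$, the rate is zero. If
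$Q(\alpha)=0$, then $\alpha$ is supported in $\bigcup Y_j$, so
$\alpha=\sum c_j\mu_j^+$ by Fact~\ref{lam} and unique ergodicity. For any such
sum, the expression in parentheses is
$\sum c_je^{-\lambda_jn}i(\mu_j^+,\mu_j^-)$, which has the stated rate.
\end{proof}

\begin{proof}[Proof of Theorem C]
Fix $\omega$ for which Theorem B holds. Let $\gamma$ be any ray, let $F$ be its
vertical foliation, and put
$$J=\{j:i(F,\mu_j^-)>0\},\qquad
\Delta_J=\max\bigl(\{A-\lambda_j:j\in J\}\cup\{\lambda_j:j\notin J\}\bigr).$$
Then $\Delta_J\ge\Delta\ge0$, and $\Delta_J=\Delta$ when
$J=\{j:\lambda_j\ge A/2\}$.

\smallskip
\emph{The lower bound.} If $j\in J$, then \eqref{minsky} and Fact~\ref{geod}
give $\nm{\mu_j^-}_{\gamma(t)}\ge C^{-1}e^t$. If $j\notin J$, then either a
multiple of $\mu_j^-$ is a summand of $F$, or $F$ is disjoint from $Y_j$. In
both cases $\nm{\mu_j^-}_{\gamma(t)}$ is bounded above, by Fact~\ref{ext} or by
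Lemma~\ref{ray}(b). On the other hand $\nm{\mu_j^-}_n=e^{\lambda_jn+o(n)}$.
Kerckhoff's formula yields
\begin{equation}\label{lower}
\liminf_{n\to\infty}\frac1n d(y_n,\gamma(An))\ge\Delta_J.
\end{equation}

\smallskip
\emph{The upper bound.} Suppose now that $F=\sum c_j\mu_j^+$, so that
$J=\{j:c_j>0\}$. We bound each term of \eqref{main} by a multiple of
$\nm{\alpha}_{\gamma(t)}$, with constants independent of $\alpha$ and of
$t\ge0$.

For $j\in J$ we have $\nm{\mu_j^+}_{\gamma(t)}\le Ce^{-t}$, because $c_j\mu_j^+$
is a summand of $F$. Also $\nm{\mu_j^-}_{\gamma(t)}\le Ce^t$, by Kerckhoff's
formula. For $j\notin J$ both norms are bounded, by Lemma~\ref{ray}(b). So
\eqref{minsky} gives
$$i(\alpha,\mu_j^\pm)\le Ce^{\mp t}\nm{\alpha}_{\gamma(t)}\quad(j\in J),\qquad
i(\alpha,\mu_j^\pm)\le C\nm{\alpha}_{\gamma(t)}\quad(j\notin J).$$
In the same way, Lemma~\ref{ray}(b) bounds each neutral term of $Q(\alpha)$ by
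$C\nm{\alpha}_{\gamma(t)}$.

A curve $c\in\CC$ has $i(c,F)=0$ and is not a component of $F$. By
Lemma~\ref{ray}(a), $C^{-1}(1+t)^{-1}\le\ell_{\gamma(t)}(c)\le C$. Apply
Lemma~\ref{twist}(a) from $y$ to $\gamma(0)$, and then along $\gamma$ in steps
of length at most one. This gives $|\tw_{\gamma(t)}-\tw_y|\le C(1+t)^2$, and
Lemma~\ref{twist}(b) yields
$$\tau_{y,c}(\alpha)\le C(1+t)^2\,\tau_{\gamma(t),c}(\alpha)
\le C(1+t)^3\nm{\alpha}_{\gamma(t)}.$$

Substituting these estimates into \eqref{main}, with $t=An$, we find
$$\nm{\alpha}_{y_n}\le e^{\Delta_Jn+o(n)}\nm{\alpha}_{\gamma(An)}$$
uniformly in $\alpha$. Together with Kerckhoff's formula and \eqref{lower}, this
shows that $\frac1n d(y_n,\gamma(An))\to\Delta_J$.

\smallskip
The assertions about $\Delta$ follow. Since all $\lambda_j$ are positive,
$\Delta=0$ exactly when they all equal $A$. In that case every ray with
$F=\sum c_j\mu_j^+$ and all $c_j>0$ tracks the path. Conversely, if $\gamma$
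tracks the path, then $\nm{F}_n\le e^{o(n)}\nm{F}_{\gamma(An)}=e^{-An+o(n)}$. So
$F=\sum c_j\mu_j^+$ by \eqref{rates}, and \eqref{lower} forces every $c_j$ to be
positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{irred}]
Since $A>0$, we have $k\ge1$. If there is no equivariant nonempty multicurve,
then $\CC$ is empty, so $k=1$ and $Y_1=S$. If $k\ge2$, then a curve in $Y_1$, a
curve in $Y_2$ and a boundary curve of $Y_1$ are distinct and disjoint, which
forces $3g-3+p\ge3$. So $k=1$ under either hypothesis. By Theorem C and
Fact~\ref{geod}, the ray from $y$ with vertical foliation $\mu_1^+$ is the only
tracking ray from $y$.
\end{proof}

\begin{remark}
The multicurve $\CC=\bigcup\partial Y_j$ can be read from $\Phi^+$, which depends
only on $(\omega_n)_{n\ge0}$. It can also be read from $\Phi^-$, which depends
only on $(\omega_n)_{n<0}$. For independent steps, $\CC$ is therefore almost
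surely constant, and is preserved by the group that the steps generate. If
that group is non-elementary, then $\CC$ is empty and the proof of the
corollary applies. Moreover, when $A>0$ every curve then grows at rate $A$, so
there is no equivariant nonempty multicurve at all.
\end{remark}

\begin{example}
Suppose $3g-3+p\ge3$, so that $S$ has two disjoint subsurfaces which are not
pairs of pants. Let $f\in\Gamma$ restrict to pseudo-Anosov classes on them, with
different stretch factors $e^{a_1}$ and $e^{a_2}$. There are nonzero
$\nu_1,\nu_2\in\ML$ with $f\nu_j=e^{a_j}\nu_j$. Let $(h_n)$ be independent and
uniformly distributed on a finite generating set of $\Gamma$ containing the
identity, and put
$$\omega_n=h_n^{-1}fh_{n+1}.$$
This process is stationary, ergodic and $1$-dependent. It takes finitely many
values, which include $f$ and $fh$ for each generator $h$, so they generate
$\Gamma$. Since $u_n=h_0^{-1}f^nh_n$, the norm $\nm{h_0^{-1}\nu_j}_n$ is within a
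bounded factor of $e^{-a_jn}$. By \eqref{rates}, both $a_1$ and $a_2$ occur among
the exponents. Hence $\Delta>0$, and almost surely no Teichm\"uller ray tracks
the path.
\end{example}

\end{document}
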